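# Sharp lifespan and shock formation for 2-D quasilinear wave equations with arbitrary small initial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the equation $\partial_t^2u-\sum_{i=1}^2\partial_i(c_i^2(u)\partial_iu)=0$ and, more generally, the 2-D equations $\partial_\alpha(g^{\alpha\beta}(u)\partial_\beta u)=0$ and $g^{\alpha\beta}(\partial u)\partial^2_{\alpha\beta}u=0$ when the null condition fails. We prove that all nonzero smooth data that are supported in a given disc and small in a fixed Sobolev norm produce a shock. The lifespan satisfies $\varepsilon\sqrt T=1+O(\varepsilon^{1/2})$, where $\varepsilon$ is the maximal compression of the radiation field. No nondegeneracy is assumed, and the smallness threshold does not depend on the shape of the data. For data $\delta(u_0,u_1)$ we obtain $\delta\sqrt{T_\delta}=\tau_0+O(\delta)$. We also determine the blowup rate and describe the singular set.

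## §1. Introduction and main result

Consider the Cauchy problem
$$\partial_t^2u-\sum_{i=1}^2\partial_i\big(c_i^2(u)\partial_iu\big)=0,\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1),\tag{1.1}$$
where $c_i(0)=1$ and $(c_1'(0),c_2'(0))\ne0$. The choice $c_1=c_2=e^{u/2}$ gives the pressure-gradient model of gas dynamics. Ding, Witt and Yin [5] found the asymptotic lifespan and the blowup mechanism for data $\delta(u_0,u_1)$, $\delta\to0$, provided that a certain function of the data has a unique, nondegenerate minimum. We remove this hypothesis, and also the restriction to multiples of a fixed pair.

We treat two classes of equations in $\mathbb R^{1+2}$:
$$\text{(I)}\quad \partial_\alpha\big(g^{\alpha\beta}(u)\partial_\beta u\big)=0,\qquad\qquad \text{(II)}\quad g^{\alpha\beta}(\partial u)\,\partial^2_{\alpha\beta}u=0 .$$
Here $g$ is real, smooth and symmetric, and $g(0)=\operatorname{diag}(-1,1,1)$. Put $U=u$ in case (I) and $U=\partial u$ in case (II), so that $g=g(U)$. The data $u_0,u_1\in C_0^\infty(B(0,M))$ are real, $M\geq1$, and
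$$\|(u_0,u_1)\|_l=\|u_0\|_{H^{l+1}}+\|u_1\|_{H^l}.$$
The lifespan $T$ is the maximal time of existence of a smooth solution with $U$ in a fixed small ball about $0$.

Write $x=r\omega$, $\omega=(\cos\theta,\sin\theta)$, $\hat\omega=(-1,\omega)$ and $\sigma=r-t$. With $R$ the Radon transform, the radiation field of the data is
$$F_0(\sigma,\theta)=\frac1{2^{3/2}\pi}\int_\sigma^\infty\frac{\varrho(s,\theta)}{\sqrt{s-\sigma}}\,ds,\qquad \varrho=R(s,\omega;u_1)-\partial_sR(s,\omega;u_0).\tag{1.2}$$
Let $a(\theta)=\nabla_Ug^{\alpha\beta}(0)\hat\omega_\alpha\hat\omega_\beta$, and set
$$F=F_0,\ \ \kappa=a\quad\text{in case (I)},\qquad F=\hat\omega\,\partial_\sigma F_0,\ \ \kappa=a\cdot\hat\omega\quad\text{in case (II)}.$$
Our only structural assumption is that the null condition fails:
$$\kappa\not\equiv0.\tag{1.3}$$
It holds for (1.1), where $\kappa=2c_1'(0)\cos^2\theta+2c_2'(0)\sin^2\theta$. We measure the data by
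$$\varepsilon=\varepsilon(u_0,u_1)=\sup_{\sigma,\theta}\big(-a(\theta)\cdot\partial_\sigma F(\sigma,\theta)\big).\tag{1.4}$$

**Theorem 1.1.** *Assume (1.3). There are $n_0\in\mathbb N$ and $\delta_0>0$, depending only on $g$ and $M$, such that (1) and (2) below hold whenever $0<\|(u_0,u_1)\|_{n_0}\le\delta_0$.*

1. *One has $\varepsilon>0$, $T<\infty$, and*
$$|\varepsilon\sqrt T-1|\le\varepsilon^{1/2}.\tag{1.5}$$

2. *One has $|U|\le\varepsilon^{1/2}$ on $[0,T)\times\mathbb R^2$. For $T/2\le t<T$, with $C'$ depending on the data,*
$$\Big|\frac{T-t}{1+\sqrt{T/t}}\,\sup_{x\neq0}\,a\cdot\partial_tU(t,x)-1\Big|\le\varepsilon^{1/2},\qquad \|\partial U(t)\|_{L^\infty}\le\frac{C'}{T-t}.\tag{1.6}$$

3. *Fix any $(u_0,u_1)\ne0$ and put $\tau_0=1/\varepsilon(u_0,u_1)$. For the data $\delta(u_0,u_1)$, as $\delta\to0^+$,*
$$\delta\sqrt{T_\delta}=\tau_0+O(\delta),\tag{1.7}$$
*$U=O(\delta)$, and $C'$ is independent of $\delta$. If at each minimum point of $a\cdot\partial_\sigma F$ some $\sigma$-derivative of positive order of this function is nonzero, then $U$ is continuous up to $t=T_\delta$. If the minimum is unique and nondegenerate, then there is exactly one blowup point.*

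**Remark 1.1.** The last sentence of (3) is the situation of [5] in case (I) and of Alinhac [1, 2] in case (II). In (1), (2) and (1.7), the set of minimum points is arbitrary.

**Remark 1.2.** Parts (1) and (2) do not follow from (3). For oscillatory data, $\varepsilon$ can be far smaller than $\|(u_0,u_1)\|_{n_0}$, so the normalized profiles $F/\varepsilon$ form an unbounded family.

**Remark 1.3.** The potential equation for 2-D irrotational isentropic flow of a polytropic gas is of type (II), with $\kappa=\gamma+1$. Hence every nontrivial, sufficiently small, smooth irrotational perturbation of a constant nonvacuum state, supported in a given disc, forms a shock.

Theorem 1.1 rests on the following description of the solution. Put
$$\tau=\varepsilon\sqrt t,\qquad \tau_*=\varepsilon\sqrt T,\qquad V=F/\varepsilon,\qquad f=a\cdot V.$$
Regarding $V$ and $f$ as functions of $(s,\theta)$, we have $\min\partial_sf=-1$.

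**Theorem 1.2.** *Let $n\ge8$. There are $n_1,K_0,p,C$, depending only on $g,M,n$, with the following property. Suppose that*
$$K\ge K_0,\qquad 0<\varepsilon\le K^{-p},\qquad \|(u_0,u_1)\|_{n_1}\le K\varepsilon .\tag{1.8}$$
*Put $\tau_1=K^{-2}$, $W=K^4$ and $D=[\tau_1,\tau_*)\times[-W,M]\times\mathbb T$. Then:*

1. *$|\tau_*-1|\le K^C\varepsilon$, and $|U|\le K^C\varepsilon$ for $t<T$.*

2. *There are smooth functions $\phi,v$ on $D$, with $J\equiv\partial_s\phi>0$, such that $U=\varepsilon r^{-1/2}v(\tau,s,\theta)$ at the point where $r-t=\phi(\tau,s,\theta)$, and*
$$\|v-V\|_{C^n(D)}+\|\phi-s-\tau f\|_{C^n(D)}\le K^C\varepsilon .\tag{1.9}$$
*In particular, $\phi$ and $v$ extend to $C^{n-1}(\overline D)$.*

3. *The set $\Sigma=\{(s,\theta):J(\tau_*,s,\theta)=0\}$ is nonempty. Let $\Gamma\subset\{t=T\}$ be its image. Then $U$ extends as a $C^2$ function to $([0,T]\times\mathbb R^2)\setminus\Gamma$, and $\partial U$ is unbounded near each point of $\Gamma$. Moreover, $U$ extends continuously to $t=T$ if and only if $\Sigma$ contains no segment on which $\theta$ is constant.*

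**Remark 1.4.** We make no claim when $\kappa\equiv0$, when $g$ depends on both $u$ and $\partial u$, or for the variational wave equation. Their asymptotic equations differ from the Burgers equation that appears here.

Lower bounds for the lifespan in terms of the radiation field go back to John [11] and Hörmander [10]. In two dimensions, matching upper bounds were proved under the nondegeneracy assumption in [1, 2, 5, 6], and for radial solutions in [14]. Shock formation without that assumption is known for nearly plane waves [17] and for short pulses [7]. The introduction of [7] still records the assumption for the small data problem.

In three dimensions, Christodoulou [3] developed a geometric method that needs no nondegeneracy; see also [4, 8]. Speck [16] proved shock formation for small multiples of any nontrivial data. Recently Klainerman, Wang, Yang and Yu [13] obtained the exact lifespan asymptotics for small multiples of fixed irrotational Euler data, and conjectured such behavior for other equations in dimensions two and three. In these results the smallness threshold depends on the profile.

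Our proof uses the characteristic coordinates of Alinhac's blowup system, as does [5], but no Nash–Moser iteration. We take two ideas from [3]. One is to combine the second angular derivative of the characteristic surfaces with a first derivative of the solution, so that no derivative is lost. The other is to let the top-order energy grow like a power of $1/\min J$. Since this power is independent of the number of derivatives, one interpolation returns to low order, and we use it in place of the descent scheme of [3]. All constants are kept polynomial in $K$. A quantitative lower bound for $\varepsilon$ then shows that all small data satisfy (1.8).

In §2 we follow the solution up to $\tau=2\tau_1$. Theorem 1.2 is proved in §3, and Theorem 1.1 in §4.

**Notation.** $Z$ denotes any of the fields $\partial_\alpha$, $t\partial_t+r\partial_r$, $x_i\partial_t+t\partial_i$, $\partial_\theta$, and $\langle\sigma\rangle=1+|\sigma|$. We set
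$$t_1=(\tau_1/\varepsilon)^2,\qquad k=640(n+3),\qquad n_1=k+10.$$
In §§2–3 we assume (1.8), and $C$ denotes constants depending only on $g,M,n$. The numbers $K_0$ and $p$ are chosen last, so that finitely many quantities of the form $CK^{-1}\log K$ and $K^C\varepsilon^{1/2}$ are small.

## §2. A first lower bound on the lifespan

In both cases $U$ solves a system
$$\mathcal P(U)\equiv\partial_\alpha\big(g^{\alpha\beta}(U)\partial_\beta U\big)-Q(U,\partial U)=0.\tag{2.1}$$
In case (I), $Q=0$. In case (II), differentiating the equation gives
$$Q_\gamma=\partial_\alpha(g^{\alpha\beta})\,\partial_\gamma U_\beta-\partial_\gamma(g^{\alpha\beta})\,\partial_\alpha U_\beta .$$
Thus $Q$ is a combination, with coefficients smooth in $U$, of the forms $\partial_\alpha U^I\partial_\gamma U^{I'}-\partial_\gamma U^I\partial_\alpha U^{I'}$.

By the local theory [10, §6.4], $U=0$ for $r\ge t+M$, and the solution continues as long as $U$ stays small and bounded in $C^2$. For $y$ supported in $r\le t+M$ we use the standard inequalities (see [10, 12, 15])
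$$|y|\le \frac{C\sum_{|\alpha|\le2}\|Z^\alpha y\|_{L^2}}{(1+t)^{1/2}\langle\sigma\rangle^{1/2}},\qquad \|\langle\sigma\rangle^{-1}y\|_{L^2}\le C\|\partial y\|_{L^2},\qquad \langle\sigma\rangle|\partial y|\le C\sum_Z|Zy|.\tag{2.2}$$
Put $E_j(y;t)=\sum_{|\alpha|\le j}\|\partial Z^\alpha y(t)\|_{L^2}$.

**Lemma 2.1.** *Let $6\le j\le k+8$ and $\rho\ge1$. Let $y$ be a smooth solution of $\mathcal P(y)=\Theta$ for $0\le t'\le t<t''$, supported in $\{r\le t+M,\ \langle\sigma\rangle\ge\rho\}$. Suppose that*
$$E_j(y;t')+\int_{t'}^{t''}\sum_{|\alpha|\le j}\|Z^\alpha\Theta\|_{L^2}\,dt\le\mathcal A,\qquad \mathcal A\le c_0,\qquad \mathcal A\sqrt{1+t''}\le c_0\sqrt\rho,$$
*with $c_0=c_0(g,M,j)$ small. Then $E_j(y;t)\le C\mathcal A$ and*
$$|\partial Z^\alpha y|+\langle\sigma\rangle^{-1}|Z^\alpha y|\le C\mathcal A(1+t)^{-1/2}\langle\sigma\rangle^{-1/2},\qquad|\alpha|\le j-2.\tag{2.3}$$

*Proof.* Suppose that $E_j\le C_1\mathcal A$ on an initial interval. The first inequality in (2.2), followed by integration inward from $r=t+M$, gives (2.3) with constant $CC_1$. In particular, $Z^\alpha y$ is small for $|\alpha|\le j-2$.

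Commute the equation with $Z^\gamma$, $|\gamma|\le j$. By the last inequality in (2.2), $g^{\alpha\beta}(y)\partial^2_{\alpha\beta}Z^\gamma y$ is bounded by $C\sum_{|\gamma'|\le j}|Z^{\gamma'}\Theta|$ plus terms
$$C\big(|\partial Z^{\gamma'}y|+\langle\sigma\rangle^{-1}|Z^{\gamma'}y|\big)|\partial Z^{\gamma''}y|,\qquad |\gamma'|,|\gamma''|\le j,\quad|\gamma'|+|\gamma''|\le j+1 .$$
Estimate the factor of lower order by (2.3), and the other in $L^2$ by Hardy's inequality. The $L^2$ norm of each product is then at most $CC_1\mathcal A\rho^{-1/2}(1+t)^{-1/2}E_j$. The energy inequality and Gronwall's lemma give $E_j\le C\mathcal Ae^{CC_1c_0}$. Choosing $C_1$ large and then $c_0$ small closes the argument. ∎

Define $G$ by $U=\varepsilon r^{-1/2}G(\tau,\sigma,\theta)$.

**Lemma 2.2.** *One has $T>4t_1$, and $|U|+E_6(U;t)\le CK\varepsilon$ for $t\le4t_1$. Moreover,*
$$|\partial_s^i\partial_\theta^lV|\le CK\langle s\rangle^{1/2-i},\qquad i+l\le k+4 .\tag{2.4}$$
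*For $\tau_1\le\tau\le2\tau_1$ and $|\sigma|\le2W$, one has $|G|\le CKW^{1/2}$ and $|G_\sigma|\le CK$, and all derivatives of $G$ of order at most $k+4$ are bounded by $K^C$. Finally,*
$$\|G(\tau_1,s+\tau_1f,\theta)-V(s,\theta)\|_{C^n([-W,M]\times\mathbb T)}\le K^C\varepsilon.\tag{2.5}$$

*Proof.* Apply Lemma 2.1 with $j=k+8$, $\rho=1$, $\mathcal A=CK\varepsilon$ and $t''=\min(T,9t_1)$. This is allowed because $\mathcal A\sqrt{1+9t_1}\le C/K$. It proves the first sentence.

Let $u^0$ be the free wave with the same data. Let $U^0=u^0$ in case (I) and $U^0=\partial u^0$ in case (II), and write $U^0=\varepsilon r^{-1/2}G^0$. Then (2.3) holds for $U^0$ at all times. For $|\alpha|\le j-1$ and $t\le 4t_1$,
$$\|Z^\alpha\Box(U-U^0)\|_{L^2}\le C(K\varepsilon)^2(1+t)^{-1/2},$$
and $E_{j-1}(U-U^0;0)\le C(K\varepsilon)^2$. Hence $E_{j-1}(U-U^0;t)\le C(K\varepsilon)^2(1+t)^{1/2}$.

Let $\bar\partial_t=\partial_t+\partial_r$ be the time derivative at fixed $\sigma$, and let $\mathcal Y$ denote any of $t\bar\partial_t,\ \sigma\partial_\sigma,\ \partial_\sigma,\ \partial_\theta$. For $|\sigma|\le t/4$ and $t\ge1$, the fields $Z$ and $\mathcal Y$ are combinations of one another, with coefficients smooth in $(\theta,\sigma/t,1/t)$. In that region, for $|\alpha|\le k+5$, we therefore have
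$$|\mathcal Y^\alpha G|+|\mathcal Y^\alpha G^0|\le CK\langle\sigma\rangle^{1/2},\qquad|\mathcal Y^\alpha(G-G^0)|\le CK^2\varepsilon\, t^{1/2}\langle\sigma\rangle^{1/2},\tag{2.6}$$
where $t\le4t_1$ in the bounds involving $G$. This gives the stated bounds on $G$. By [10, Theorem 6.2.1], $G^0\to V$ as $t\to\infty$, locally uniformly in $\sigma$ and with all derivatives. So (2.4) follows as well.

To prove (2.5), we work in $|\sigma|\le2W$, $t\ge t_0\equiv8W$. All remainder estimates below remain valid after up to $n$ derivatives in $(\sigma,\theta)$. One has
$$-r^{1/2}\Box(r^{-1/2}\psi)=2\bar\partial_t\psi_\sigma-\bar\partial_t^2\psi+r^{-2}(\psi_{\theta\theta}+\psi/4),\qquad \Box=\partial_t^2-\Delta.\tag{2.7}$$
Hence $\bar\partial_tG^0_\sigma=O(K^Ct^{-2})$. Integrating from $\sigma=M$ and from $t=\infty$ gives $G^0-V=O(K^C/t)$.

Next, $\partial_\alpha=\hat\omega_\alpha\partial_\sigma+O(t^{-1})\mathcal Y$, and the terms quadratic in $G_\sigma$ cancel in $Q$. So for $t\le t_1$, (2.1), (2.6) and (2.7) give
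$$2\bar\partial_t(G-G^0)_\sigma+\varepsilon t^{-1/2}\partial_\sigma\big((a\cdot G)G_\sigma\big)=O(K^C\varepsilon t^{-3/2}).$$
The cubic terms belong to the remainder because $\varepsilon\sqrt t\le1$. Put $G^\sharp=G-G^0+V$, which equals $G+O(K^C/t)$, and integrate from $\sigma=M$:
$$\bar\partial_tG^\sharp+\frac{\varepsilon}{2\sqrt t}(a\cdot G^\sharp)G^\sharp_\sigma=O(K^C\varepsilon t^{-3/2}).$$
For fixed $(s,\theta)\in[-W,M]\times\mathbb T$, let $\tilde G(t)$ be the value of $G^\sharp$ at $\sigma=s+\tau f(s,\theta)$, minus $V(s,\theta)$. Then
$$\frac{d\tilde G}{dt}=-\frac{\varepsilon}{2\sqrt t}(a\cdot\tilde G)\,G^\sharp_\sigma+O(K^C\varepsilon t^{-3/2}),\qquad\tilde G(t_0)=O(K^C\varepsilon).$$
The coefficient of $\tilde G$ has integral at most $CK\tau_1\le1$. Gronwall's lemma, and induction on the number of $(s,\theta)$-derivatives, give $\|\tilde G(t_1)\|_{C^n}\le K^C\varepsilon$. This proves (2.5). ∎

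## §3. Proof of Theorem 1.2

We write $\mathcal S(z)$ for any smooth function of $(\tau,\theta,z)$, possibly depending on $\varepsilon$, with the following property. On a set $\tau_1\le\tau\le2$, $|z|\le K^{C_1}$, its derivatives up to any fixed order are bounded by a power of $K$, once $p$ is large. The functions below have this property because they are built from $\tau^{\pm1}$, $z$, $\omega$, and fixed smooth functions of small arguments.

### (A) The blowup system

Let $y^i$ be the coordinates $(\tau,\sigma,\theta)$, and let indices $A,B$ range over $\{\tau,\theta\}$. Put
$$\mu=\varepsilon r^{-1/2},\qquad h^{ij}=\varepsilon^{-2}\tau\,g^{\alpha\beta}\,\partial_\alpha y^i\,\partial_\beta y^j .$$
We have $r=\varepsilon^{-2}\tau^2+\sigma$, $\partial_\alpha\sigma=\hat\omega_\alpha$, $\partial_\alpha\tau=\varepsilon^2\delta_{\alpha0}/(2\tau)$ and $\partial_\alpha\theta=r^{-1}\partial_\theta\hat\omega_\alpha$. With $\mathcal S=\mathcal S(\sigma,G)$, this gives
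$$\begin{aligned}&h^{\sigma\sigma}=a\cdot G+\varepsilon^2\mathcal S,&&h^{\sigma\tau}=\tfrac12+\varepsilon^2\mathcal S,&&h^{\sigma\theta}=\varepsilon^2\mathcal S,\\&h^{\tau\tau}=-\frac{\varepsilon^2}{4\tau}+\varepsilon^4\mathcal S,&&h^{\theta\theta}=\frac{\varepsilon^2}{\tau^3}+\varepsilon^4\mathcal S,&&h^{\tau\theta}=\varepsilon^4\mathcal S.\end{aligned}\tag{3.1}$$
Since $\mu^2\,dt\,dx=2\tau\,d\tau\,d\sigma\,d\theta$, equation (2.1) becomes
$$\partial_i(h^{ij}\partial_jG)=\varepsilon^{-2}\tau\mu^{-1}\big(Q-G\,\partial_\alpha(g^{\alpha\beta}\partial_\beta\mu)\big)=\varepsilon^2\mathcal F.\tag{3.2}$$
Here $\mathcal F$ is a combination, with coefficients $\mathcal S(\sigma,G)$, of $1$, $\partial_iG^I$ and $\partial_iG^I\partial_jG^{I'}-\partial_jG^I\partial_iG^{I'}$. Indeed, $\mu$ and $1/r$ are of the form $\varepsilon^2\mathcal S$, and so is every $2\times2$ minor of $(\partial_\alpha y^i)$.

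Let $v(\tau,s,\theta)=G(\tau,\phi(\tau,s,\theta),\theta)$ and $(\nu_\tau,\nu_\sigma,\nu_\theta)=(-\phi_\tau,1,-\phi_\theta)$. We require $h^{ij}\nu_i\nu_j=0$. By (3.1) and the implicit function theorem, the root near $\phi_\tau=a\cdot v$ gives the problem
$$\phi_\tau=a\cdot v+\varepsilon^2\mathcal S_1(\phi,v,\phi_\theta),\qquad\phi|_{\tau=\tau_1}=s+\tau_1f .\tag{3.3}$$
As $G$ is given, this is a scalar first-order equation for $\phi$, with $s$ as a parameter. By the method of characteristics, its solution continues smoothly in $\tau<\tau_*$ as long as it stays bounded in $C^2$ and in the domain of $\mathcal S_1$. For $s\ge M$ one has $\phi=s$ and $v=0$.

In parts (A)–(F), $\partial$ now stands for $(\partial_\tau,\partial_s,\partial_\theta)$. Put
$$w=(\phi,v,\partial\phi,\partial v),\qquad \eta=\varepsilon\phi_{\theta\theta},\qquad \mathsf a=a+\varepsilon^2\frac{\partial\mathcal S_1}{\partial v},\qquad \ell=-\varepsilon^2\frac{\partial\mathcal S_1}{\partial\phi_\theta},\qquad L=\partial_\tau+\ell\,\partial_\theta .$$
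Since $v_s=G_\sigma J$, the function $J$ solves a homogeneous linear equation along $L$. It is positive at $\tau_1$, so it remains positive.

**Lemma 3.1.** *There are coefficients $b=\tau^{-3}+\varepsilon^2\mathcal S$, $d=(4\tau)^{-1}+\varepsilon^2\mathcal S$ and $c=\varepsilon^2\mathcal S$, with $\mathcal S=\mathcal S(\phi,v,\partial\phi)$, such that, for*
$$\underline L=-\partial_s+\varepsilon^2J(d\,\partial_\tau+c\,\partial_\theta),\qquad P=L\underline L-\varepsilon^2bJ\partial_\theta^2,$$
*one has*
$$L\partial\phi=\partial(a\cdot v)+\varepsilon^2\mathcal S(w),\tag{3.4}$$
$$L\eta=\varepsilon\,\mathsf a\cdot v_{\theta\theta}+\varepsilon\mathcal S(w,\eta),\tag{3.5}$$
$$Pv+\varepsilon^2b\,v_s\,\phi_{\theta\theta}=\varepsilon^2\mathcal S(w).\tag{3.6}$$

*Proof.* Differentiating (3.3) once gives (3.4). Differentiating it twice in $\theta$ gives (3.5), because the remaining terms containing $\phi_{\theta\theta}$ are multiples of $\varepsilon^2\phi_{\theta\theta}=\varepsilon\eta$ or $\varepsilon^2\phi_{\theta\theta}^2=\eta^2$.

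For (3.6) we use two identities, valid for $G$ and for any vector field $X$:
$$\partial_jG=\nu_jv_s/J+\delta_j^Av_A,\qquad J\,\partial_{y^i}X^i=\partial_s(\nu_iX^i)+\partial_A(JX^A).$$
The first identity and antisymmetry show that $J\mathcal F=\mathcal S(w)$.

Let $\Lambda^A=2h^{A\sigma}-2h^{AB}\phi_B$. This is minus the derivative of $h^{ij}\nu_i\nu_j$ with respect to $\phi_A$. Hence $\Lambda^A\partial_A=\Lambda^\tau L$, where $\Lambda^\tau=1+\varepsilon^2\mathcal S$. Using $h^{ij}\nu_i\nu_j=0$, we find
$$\begin{aligned}J\partial_i(h^{ij}\partial_jG)&=\tfrac12\partial_s(\Lambda^Av_A)+\partial_A\big(\tfrac12\Lambda^Av_s+Jh^{AB}v_B\big)\\&=\Lambda^\tau Lv_s+h^{AB}(Jv_{AB}-v_s\phi_{AB})+\varepsilon^2\mathcal S(w).\end{aligned}$$
In the last step, the two terms $h^{AB}J_Av_B$ cancel. Define $b,c,d$ by
$$h^{AB}\partial_A\partial_B=\varepsilon^2\Lambda^\tau(b\,\partial_\theta^2-dL\partial_\tau-cL\partial_\theta).$$
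They have the stated form by (3.1). By (3.4), the quantities $L\phi_A$, $L(Jd)$ and $L(Jc)$ are of the form $\mathcal S(w)$. Dividing by $-\Lambda^\tau$ gives (3.6). ∎

### (B) The local solution and the bootstrap assumption

For $\bar\tau<\min(\tau_*,2)$, put $D_{\bar\tau}=[\tau_1,\bar\tau]\times[-W,M]\times\mathbb T$ and
$$X(\bar\tau)=\|v-V\|_{C^n(D_{\bar\tau})}+\|\phi-s-\tau f\|_{C^n(D_{\bar\tau})},\qquad e=(v_\tau,\ \phi_\tau-a\cdot v).$$
Integration in $\tau$ and (2.5) give
$$X(\bar\tau)\le K^C\big(\varepsilon+\|e\|_{C^n(D_{\bar\tau})}\big).\tag{3.7}$$
By (3.6), $v_{\tau s}=\varepsilon^2\mathcal S(w,\partial w)$. Integrating from $s=M$ and using (3.3), we obtain, for $0\le l\le n$,
$$\|(\phi,v)\|_{C^{l+2}(D_{\bar\tau})}\le K^C\quad\Longrightarrow\quad\|e\|_{C^l(D_{\bar\tau})}\le K^{C'}\varepsilon^2 ,\tag{3.8}$$
where $C'$ depends on $C$.

We claim that $\phi$ exists on $D_{2\tau_1}$ and that
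$$\|(\phi,v)\|_{C^{k+2}(D_{2\tau_1})}\le K^C.\tag{3.9}$$
Assume, on a subinterval, that $|\phi|\le2W$ and $\|\phi\|_{C^{k+2}}\le K^{C_1}$. Lemma 2.2 improves the first bound to $W+C\tau_1KW^{1/2}$. For an $(s,\theta)$-derivative with $1\le|\alpha|\le k+2$, (3.3) gives
$$L\partial^\alpha\phi=(a\cdot G_\sigma)\partial^\alpha\phi+\cdots .$$
The dots stand for a polynomial in lower derivatives of $\phi$ with coefficients $O(K^C)$, and for terms with a factor $\varepsilon^2$. The latter are at most $1$ when $p$ is large. Since $\tau_1|G_\sigma|\le C/K$, Gronwall's lemma and induction give a bound $K^{C_2}$, with $C_2$ independent of $C_1$. Derivatives involving $\tau$ are read off from (3.3). Taking $C_1>C_2$ proves (3.9).

By (3.7)–(3.9), $X(2\tau_1)\le K^C\varepsilon$. We now assume that $\phi$ exists on $D_{\bar\tau}$ for some $\bar\tau\geq2\tau_1$, and that
$$X(\bar\tau)\le\varepsilon^{1/2}.\tag{3.10}$$
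Then $\|(\phi,v)\|_{C^n(D_{\bar\tau})}\le K^C$. We shall improve (3.10) to $X(\bar\tau)\le K^C\varepsilon$.

### (C) The minimum of $J$ and the weight

Let $m(\tau)=\min_{s,\theta}J$. Then $0<m\le1$, since $J=1$ at $s=M$. With $X=X(\bar\tau)$, we have $J=1+\tau f_s+O(X)$ and $J_\tau=f_s+O(X)$. By (2.4), $f_s$ attains its minimum $-1$ in $s>-W$.

It follows that $m=1-\tau+O(X)$, and that $f_s=-1+O(K^2X)$ wherever $J=m$. At almost every time, the derivative of the Lipschitz function $m$ equals $J_\tau$ at such a point. Thus
$$m=1-\tau+O(X),\qquad m'=-1+O(K^2X).\tag{3.11}$$
In particular, $m'\le-\frac12$ and $\tau+m\ge\frac12$. Hence
$$\int_{\tau_1}^{\bar\tau}\frac{d\tau}{\tau m}\le C\log K+4\log\frac1{m(\bar\tau)},\qquad\int_{\tau_1}^{\bar\tau}\frac{d\tau}{\sqrt m}\le4 .\tag{3.12}$$

Both $LJ$ and $\mathsf a\cdot v_s$ equal $f_s+O(K^C\varepsilon^{1/2})$, and $\tau|f_s|\le J+1+X$. So each is at most $(J+2)/\tau\le3J/(\tau m)$ in absolute value. Also, $|Lb|/b+|\ell_\theta|\le4/\tau$. Therefore
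$$|LJ|+|\mathsf a\cdot v_s|+J\frac{|Lb|}b+J|\ell_\theta|\le\frac{\lambda J}{16},\qquad\text{where }\lambda=\frac{160}{\tau m}.\tag{3.13}$$
It is essential that the constant $160$ depends on neither $k$ nor $K$.

Define
$$\varpi=\exp\Big(\frac sW-\int_{\tau_1}^\tau\lambda\Big),\qquad\|y\|^2=\int_{D_{\bar\tau}}\varpi|y|^2,\qquad\|y\|_+=\big\|\sqrt{\lambda/J}\,y\big\|,\qquad\|y\|_-=\big\|y/\sqrt{\lambda J}\big\| .$$
Let $|y|_0$ be the $L^2$ norm on $\{\tau=\tau_1\}$. Since $\lambda J\ge1$ and $J\le CK$,
$$\|y\|_-\le\|y\|\le\|Jy\|_+,\qquad \|y\|\le K^C\|y\|_+,\qquad\|\lambda y\|_-=\|y\|_+ .$$

### (D) Linear estimates

**Lemma 3.2.** *For smooth $y$,*
$$\|y\|_+\le4\|Ly\|_-+K^C|y|_0.\tag{3.14}$$
*If in addition $\partial y=0$ on $s=M$, then*
$$\|\underline Ly\|_+\le4\|Py\|_-+K^C\big(\varepsilon^2\|\partial y\|+|\partial y|_0\big),\tag{3.15}$$
$$\varepsilon\|\partial y\|\le K^C\big(\|Py\|+|\partial y|_0\big).\tag{3.16}$$

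*Proof.* The divergence of $\varpi J^{-1}L$ is $-\varpi J^{-1}(\lambda+LJ/J-\ell_\theta)$. By (3.13),
$$\int\varpi J^{-1}L(y^2)\ge\tfrac12\|y\|_+^2-K^C|y|_0^2 .\tag{3.17}$$
The left side is at most $2\|y\|_+\|Ly\|_-$, which proves (3.14).

For $\beta=1$ or $\beta=b$, the divergence of $\varpi\beta\underline L$ is
$$-\varpi\beta\big(W^{-1}+\varepsilon^2Jd\lambda+O(K^C\varepsilon^2)\big).$$
The field $\underline L$ points outward on $s=-W$ and on $\tau=\bar\tau$. Also $b\ge\frac1{16}$ and $d>0$. So, for $\psi$ vanishing on $s=M$,
$$\int\varpi\beta\,\underline L(\psi^2)\ge\frac1{32W}\|\psi\|^2-K^C|\psi|_0^2.\tag{3.18}$$
Note that $b_\theta$ and the coefficients of $[\partial_\theta,\underline L]$ and $[L,\underline L]$ are $O(K^C\varepsilon^2)$.

Multiply $Py$ by $2\varpi J^{-1}\underline Ly$, and integrate the angular term by parts:
$$2\int\varpi J^{-1}Py\,\underline Ly=\int\varpi J^{-1}L\big((\underline Ly)^2\big)+\varepsilon^2\int\varpi b\,\underline L(y_\theta^2)+O(K^C\varepsilon^4\|\partial y\|^2).$$
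By (3.17) and (3.18),
$$\tfrac12\|\underline Ly\|_+^2+\frac{\varepsilon^2}{32W}\|y_\theta\|^2\le2\|Py\|_-\|\underline Ly\|_++K^C\big(\varepsilon^4\|\partial y\|^2+|\partial y|_0^2\big).$$
This proves (3.15). It also gives
$$\|\underline Ly\|+\varepsilon\|y_\theta\|\le K^C\big(\|Py\|+\varepsilon^2\|\partial y\|+|\partial y|_0\big).\tag{3.19}$$

Next multiply $Py$ by $2\varpi Ly$:
$$2\int\varpi\,Py\,Ly=\int\varpi\,\underline L\big((Ly)^2\big)+\varepsilon^2\int\varpi bJ\,L(y_\theta^2)+O\big(K^C\varepsilon^2(\|\partial y\|\,\|Ly\|+\|y_\theta\|^2)\big).$$
Integrate the second term on the right by parts. The contributions of $\lambda$ and of $\tau=\bar\tau$ are nonnegative, so this term is at least $-K^C\varepsilon^2(\|y_\theta\|^2+|y_\theta|_0^2)$. By (3.18) and (3.19), $\|Ly\|$ is then also bounded by the right side of (3.19).

Finally, $|\partial y|\le C(|Ly|+|\underline Ly|+|y_\theta|)$. Absorbing $K^C\varepsilon^2\|\partial y\|$ gives (3.16). ∎

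### (E) The top-order estimate

Put $z=(w,\eta)$ and $\mathcal N=1+\varepsilon\sum_{|\alpha|\le k}\|\partial^\alpha z\|$, which is finite.

**Lemma 3.3.** *Under (3.10), $\mathcal N\le K^C$.*

*Proof.* For $|\alpha|\le k$, we first claim that
$$\|\partial^\alpha\mathcal S(z)\|+\|[\partial^\alpha,\mathcal S(z)]\partial z\|\le K^C\Big(1+\sum_{|\beta|\le k}\|\partial^\beta z\|\Big).\tag{3.20}$$
Without the weight, and on any $D_{\tau'}$ with $2\tau_1\le\tau'\le\bar\tau$, these are the Moser product and commutator inequalities. Their constants are polynomial in $K$, because $\|z\|_{C^1}\le K^C$ and the sides of $D_{\tau'}$ lie between $K^{-2}$ and $2K^4$. For $\tau'\le2\tau_1$ they follow from (3.9).

Now $\varpi$ is comparable to the decreasing function $\varpi_0=\exp(-\int_{\tau_1}^\tau\lambda)$, and
$$\int_{D_{\bar\tau}}\varpi_0\,\psi=\varpi_0(\bar\tau)\int_{D_{\bar\tau}}\psi+\int_{\tau_1}^{\bar\tau}|\varpi_0'(\tau')|\Big(\int_{D_{\tau'}}\psi\Big)d\tau'.$$
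So averaging the squared unweighted inequalities gives (3.20).

Write $\mathcal R$ for any function with $\|\mathcal R\|\le K^C\varepsilon\mathcal N$, and $\mathcal B$ for any number of the form $K^C(1+\varepsilon\mathcal N)$. By (3.20), both $\varepsilon^2\partial^\alpha\mathcal S(z)$ and $\varepsilon^2[\partial^\alpha,\mathcal S(z)]\partial z$ are of type $\mathcal R$. All traces on $\tau=\tau_1$ that occur below are bounded by $K^C$, by (3.9).

Fix $|\alpha|\le k$ and put
$$\dot v=\partial^\alpha v,\qquad q=\mathsf a\cdot\dot v,\qquad\zeta=\varepsilon b\,\partial^\alpha\eta=\varepsilon^2b\,\partial^\alpha\phi_{\theta\theta}.$$
The coefficients of $P+\partial_\tau\partial_s$ and of $L-\partial_\tau$ are of the form $\varepsilon^2\mathcal S(w)$. Applying $\partial^\alpha$ to (3.6), and $\varepsilon b\,\partial^\alpha$ to (3.5), therefore gives
$$P\dot v=-v_s\zeta+\mathcal R,\qquad L\zeta=\frac{Lb}b\zeta+\varepsilon^2b\,\mathsf a\cdot\dot v_{\theta\theta}+\mathcal R.\tag{3.21}$$
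The functions $L\mathsf a$, $\underline L\mathsf a$ and $L\underline L\mathsf a$ are $O(K^C\varepsilon^2)$. Hence
$$Pq=-(\mathsf a\cdot v_s)\zeta+\mathcal R,\qquad L\zeta=\frac{Lb}b\zeta+\varepsilon^2b\,q_{\theta\theta}+\mathcal R .$$
For $Y=J\zeta-\underline Lq$, the second derivatives of $q$ cancel:
$$LY=\Big(LJ+J\frac{Lb}b\Big)\zeta-Pq+\mathcal R=\Big(LJ+J\frac{Lb}b+\mathsf a\cdot v_s\Big)\zeta+\mathcal R .$$
By (3.13), each of $\|Pq\|_-$ and $\|LY\|_-$ is at most $\frac1{16}\|J\zeta\|_++\mathcal B$. Then (3.14) and (3.15) yield
$$\|J\zeta\|_+\le\|Y\|_++\|\underline Lq\|_+\le\tfrac12\|J\zeta\|_++\mathcal B .$$
Thus $\|\zeta\|\le\mathcal B$, and so $\varepsilon\|\partial^\alpha\eta\|\le\mathcal B$.

Now (3.16), applied componentwise to the first equation in (3.21), gives $\varepsilon\|\partial\partial^\alpha v\|\le\mathcal B$. By (3.4),
$$L\partial\partial^\alpha\phi=\partial\partial^\alpha(a\cdot v)+\mathcal R,$$
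so (3.14) gives $\varepsilon\|\partial\partial^\alpha\phi\|\le\mathcal B$. The undifferentiated functions $\phi,v$ are bounded by $K^C$. Summing over $\alpha$, we obtain $\mathcal N\le K^C(1+\varepsilon\mathcal N)$, and the lemma follows. ∎

### (F) Closing the bootstrap

By (3.12), $\varpi\ge K^{-C}m(\bar\tau)^{640}$ on $D_{\bar\tau}$. Lemma 3.3, and (3.8) with $l=0$, give the unweighted bounds
$$\|e\|_{H^k(D_{\bar\tau})}\le K^C\varepsilon^{-1}m(\bar\tau)^{-320},\qquad\|e\|_{L^2(D_{\bar\tau})}\le K^C\varepsilon^2 .$$
Since $(n+3)/k=1/640$, Sobolev's inequality and interpolation yield
$$\|e\|_{C^{n+1}(D_{\bar\tau})}\le K^C\|e\|_{H^{n+3}(D_{\bar\tau})}\le K^C\varepsilon^{2-3/640}\,m(\bar\tau)^{-1/2}.$$
The same holds with $\bar\tau$ replaced by any $\tau'\in[2\tau_1,\bar\tau]$.

For $|\alpha|\le n$, integrate $\partial_\tau\partial^\alpha e$ from $2\tau_1$, where $\partial^\alpha e=O(K^C\varepsilon^2)$. The second bound in (3.12) gives $\|e\|_{C^n(D_{\bar\tau})}\le K^C\varepsilon$. By (3.7),
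$$X(\bar\tau)\le K^C\varepsilon\le\tfrac12\varepsilon^{1/2}.$$

By continuity, $\phi$ exists and obeys this bound for all $\bar\tau<\min(\tau_*,2)$. Since $m>0$, (3.11) forces $\tau_*\le1+K^C\varepsilon$. In particular $T<\infty$, and part (2) of the theorem is proved.

### (G) The region behind the strip

From here on, $\partial$ is again the Cartesian gradient. Consider $-W\le s\le-W/8$, in the variables $(\tau,s/W,\theta)$. By (2.4) and (1.9), the $C^n$ norm of $(\phi-s)/W$ is at most $C/K$, and that of $v$ is at most $CKW^{1/2}$. Inverting the change of variables, we obtain
$$|Z^\alpha U|\le CK\varepsilon\,t^{-1/2}W^{1/2}\quad\text{for }|\alpha|\le8,\quad -W/2\le\sigma\le-W/4,\quad t_1\le t<T.\tag{3.22}$$

Let $\chi=\chi(\sigma/W)$ be a cutoff equal to $1$ for $\sigma\le-W/2$ and to $0$ for $\sigma\ge-W/4$. Then $\Theta=\mathcal P(\chi U)-\chi\mathcal P(U)$ is supported in the region of (3.22), whose time slices have area at most $CtW$. By (2.7), the linear part of $\Theta$ is $2W^{-1}\chi'\,r^{-1/2}\bar\partial_t(r^{1/2}U)$. Each nonlinear term contains two Cartesian derivatives, and each of these gains $W^{-1}$ by (2.2). Hence
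$$\sum_{|\alpha|\le6}\|Z^\alpha\Theta(t)\|_{L^2}\le CK\varepsilon\,t^{-1}+C(K\varepsilon)^2t^{-1/2}W^{-1/2}.$$
The integral of this over $[t_1,T)$ is at most $CK\varepsilon\log K$. Also $E_6(\chi U;t_1)\le CK\varepsilon$, by Lemma 2.2 and Hardy's inequality.

Apply Lemma 2.1 to $\chi U$ with $j=6$, $\rho=W/4$ and $\mathcal A=CK\varepsilon\log K$. This is allowed because $\mathcal A\sqrt{1+T}\le CK\log K\le c_0\sqrt\rho$. For $\sigma\le-W/2$ and $t_1\le t<T$, we get
$$|U|\le CK\varepsilon\log K,\qquad|\partial^\alpha U|\le C\,\frac{\log K}K\,\varepsilon t^{-1/2}\quad(1\le|\alpha|\le5).\tag{3.23}$$

### (H) End of the proof

The region of (3.23) and the image of $D$ cover the support of $U$ for $t_1\le t<T$. Together with Lemma 2.2, this gives $|U|\le K^C\varepsilon$.

If $m(\tau_*)>0$, then $U$ would be bounded in $C^2$ up to time $T$, and the solution would continue. Hence $m(\tau_*)=0$, so $\Sigma\neq\emptyset$. By (3.11),
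$$\tau_*=1+O(K^C\varepsilon),\qquad m(\tau)=(1+O(K^C\varepsilon))(\tau_*-\tau).\tag{3.24}$$
This proves part (1).

In the image of $D$, the chain rule gives
$$\partial_\alpha U=\varepsilon r^{-1/2}\Big(\big(\hat\omega_\alpha+O(K^C\varepsilon^2)\big)\frac{v_s}J+O(K^C\varepsilon^2)\Big).\tag{3.25}$$
On $\Sigma$ one has $a\cdot v_s=-1+O(K^C\varepsilon)$. So $\partial U$ is unbounded near each point of $\Gamma$.

The function $\phi(\tau_*,\cdot,\theta)$ is nondecreasing. Therefore a point of the strip at time $T$ that is not in $\Gamma$ has a single preimage, at which $J>0$. The inverse function theorem and (3.23) give the $C^2$ extension.

If $\Sigma$ contains no segment with constant $\theta$, then $(\tau,s,\theta)\mapsto(\tau,\phi,\theta)$ is injective on the compact set $\overline D$. It is then a homeomorphism onto its image, and $U$ extends continuously. If $\Sigma$ contains such a segment, then the segment is mapped to one point, while $a\cdot v$ is strictly monotone along it. In that case no continuous extension exists. ∎

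## §4. Proof of Theorem 1.1

It is classical that $\varepsilon>0$ for nonzero data; see [10, Chapter 6]. We need a quantitative version.

**Lemma 4.1.** *Assume (1.3). Let $l\ge0$, $n_0>l+6$ and $\vartheta=(l+8)/(n_0+2)$. Then, with $C=C(g,M,l,n_0)$,*
$$\|(u_0,u_1)\|_l\le C\varepsilon^{1-\vartheta}\|(u_0,u_1)\|_{n_0}^\vartheta .$$

*Proof.* Let $I\psi(\sigma)=\int_\sigma^\infty\psi(s)(s-\sigma)^{-1/2}ds$. Then $I$ commutes with $\partial_\sigma$, and $I^2\psi=\pi\int_\sigma^\infty\psi$. Fix $\theta$ and take $\psi=a\cdot\partial_\sigma F$. With $\iota=0$ in case (I) and $\iota=1$ in case (II), (1.2) gives
$$I\psi=-2^{-3/2}\kappa(\theta)\,\partial_\sigma^\iota\varrho .$$
Since $\varrho$ is smooth and supported in $[-M,M]$, evaluation at $\sigma=-M$ gives
$$\int_{-M}^M\psi(s)(s+M)^{-1/2}\,ds=0 .$$
As $\psi\ge-\varepsilon$, it follows that $\|\psi\|_{L^1(-M,M)}\le C\varepsilon$. Hence $\|I\psi\|_{L^1(-M,M)}\le C\varepsilon$, and therefore $|\kappa(\theta)|\,\|\varrho(\cdot,\theta)\|_{L^1}\le C\varepsilon$.

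The Fourier transform of $\varrho(\cdot,\theta)$ at frequency $\xi_0$ is $\hat u_1(\xi_0\omega)-i\xi_0\hat u_0(\xi_0\omega)$. For $\xi=|\xi|\omega$, use this with $(|\xi|,\theta)$ and with $(-|\xi|,\theta+\pi)$. We obtain
$$|\kappa(\theta)\kappa(\theta+\pi)|\,\big(|\hat u_1(\xi)|+|\xi||\hat u_0(\xi)|\big)\le C\varepsilon .$$
The function $\kappa(\theta)\kappa(\theta+\pi)$ is a nonzero $\pi$-periodic trigonometric polynomial of degree at most $6$. So $\Pi(\xi)=|\xi|^6\kappa(\theta)\kappa(\theta+\pi)$ is a nonzero polynomial, and
$$\|\Pi(-i\nabla)u_0\|_{H^{-7}}+\|\Pi(-i\nabla)u_1\|_{H^{-8}}\le C\varepsilon .$$

By Hörmander's inequality [9], every nonzero polynomial $\Pi$ satisfies $\|y\|_{L^2}\le C\|\Pi(-i\nabla)y\|_{L^2}$ for all $y\in C_0^\infty(B(0,M))$. Apply this to the derivatives of $u_1$ of order at most $l$, and interpolate $\Pi(-i\nabla)u_1$ between $H^{-8}$ and $H^{n_0-6}$. The same argument, with all Sobolev indices raised by one, applies to $u_0$. ∎

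*Proof of (1) and (2).* Take $n=8$ in Theorem 1.2. We may enlarge $p$ so that $K^C\varepsilon\le\varepsilon^{1/2}$ for all the constants $C$ that occur. Choose $n_0$ so that $\vartheta\le1/p$ in Lemma 4.1 with $l=n_1$.

By Lemma 4.1 and (1.2), $0<\varepsilon\le C\delta_0$. For small $\delta_0$, the lemma gives $\|(u_0,u_1)\|_{n_1}\le\varepsilon^{1-1/p}$. Hence (1.8) holds with $K=\varepsilon^{-1/p}$. Theorem 1.2 then gives (1.5) and the bound on $U$.

Let $T/2\le t<T$. By (3.25) and (1.9), in the image of $D$ we have
$$a\cdot\partial_tU=\frac\varepsilon{\sqrt t}\Big(-\frac{f_s}J+\frac{O(K^C\varepsilon)}m\Big),\qquad|\partial U|\le\frac{CK\varepsilon}{m\sqrt t}.$$
One has $-f_s\le1$ everywhere, and $-f_s=1+O(K^C\varepsilon)$ where $J=m$. Behind the strip, (3.23) gives $(1+|a|)|\partial U|\le\frac12\varepsilon t^{-1/2}$. Hence
$$\sup_{x\neq0} a\cdot\partial_tU=(1+O(K^C\varepsilon))\frac{\varepsilon}{m\sqrt t}.$$
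By (3.24),
$$\frac\varepsilon{m\sqrt t}=(1+O(K^C\varepsilon))\,\frac{1+\sqrt{T/t}}{T-t}.$$
This proves (1.6), with $C'=CK$.

*Proof of (3).* For the data $\delta(u_0,u_1)$, one has $\varepsilon=\delta/\tau_0$, and $V$ and $f$ do not depend on $\delta$. For each $n$, condition (1.8) therefore holds with a fixed $K$ when $\delta$ is small. This gives (1.7), $U=O(\delta)$, and the uniformity of $C'$.

On $\Sigma$ one has $f_s=-1+O(\delta)$. So $\Sigma$ lies in any prescribed neighborhood of the compact set of minimum points of $f_s$, once $\delta$ is small.

Suppose that at each minimum point $\partial_s^if_s\ne0$ for some $i\ge1$. Cover the minimum points by finitely many open sets, on each of which one such derivative is bounded away from zero. Take $n$ at least two more than the largest $i$ that occurs. By (1.9), on the corresponding set,
$$\partial_s^iJ(\tau_*,\cdot)=\tau_*\partial_s^if_s+O(\delta)\ne0 .$$
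Hence $\Sigma$ contains no segment with constant $\theta$, and $U$ is continuous up to $T_\delta$ by Theorem 1.2(3).

If the minimum is unique and nondegenerate, then (1.9) shows that $J(\tau_*,\cdot)$ is strictly convex on a fixed disc about it. Since $J\geq0$, the set $\Sigma$ is a single point, and so is $\Gamma$. ∎
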